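\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Ric{\operatorname{Ric}}
\newcommand\gap{\operatorname{gap}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\renewcommand\P{\mathbb{P}}
\newcommand\F{\mathscr{F}}
\newcommand\Cyl{\mathscr{C}}
\newcommand\Dom{\mathscr{D}}
\newcommand\En{\mathcal{E}}
\newcommand\tM{\widetilde{M}}
\newcommand\vd{\mathrm{d}}
\newcommand\e{\mathrm{e}}
\newcommand\one{\mathbf{1}}
\newcommand\ptr{/\!/}

\begin{document}

\title[Spectral gap on path space for large times]{Spectral gap on Riemannian path space for large times: splitting and harmonic functions}
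\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the spectral gap of the Ornstein-Uhlenbeck operator on the path space over a closed Riemannian manifold behaves as the time horizon $T$ tends to infinity. No curvature assumption is made. The gap stays bounded away from zero if and only if the universal cover is the Riemannian product of a Euclidean space and a compact manifold; in all other cases it is $O(1/T)$. Its exponential rate of decay exists and equals the best rate at which a non-constant harmonic function on the universal cover can converge along Brownian motion. We compute this rate for amenable fundamental groups, for surfaces and for hyperbolic manifolds. The results are then extended to paths of infinite length. There the kernel of the operator is the $L^2$ space of the Poisson boundary, and the Poincar\'e inequality may hold while the log-Sobolev inequality fails.
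\end{abstract}

\maketitle

\section{Introduction}\label{Sect:1}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d\geq2$, with Levi-Civita connection $\nabla$ and Laplacian $\Delta$. We write $\tM$ for the universal cover and $\Gamma=\pi_1(M)$ for its deck group, and we fix a constant $K$ such that $-K\leq\Ric\leq K$.

The Laplacian of $M$ always has a spectral gap, and curvature is needed only to estimate it. For the Ornstein-Uhlenbeck operator on the space of Brownian paths of duration $T$, the usual estimates of the gap also rest on Ricci bounds. They degenerate as $T\to\infty$ unless the Ricci curvature is positive or zero. In this article we ask whether this degeneration is real, and which features of $M$ govern the gap for large $T$.

We first recall some background. After Driver's quasi-invariance theorem \cite{Dr}, Fang \cite{Fa} proved the Poincar\'e inequality on path space for each fixed $T$. The log-Sobolev inequality followed in \cite{AE,Hs97,CHL}. Naber \cite{Na} showed that suitable families of such inequalities characterize two-sided Ricci bounds, which made the exact size of the gap a geometric question. Under the condition $k_1\leq\Ric\leq k_2$, Fang and Wu \cite{FW} and Cheng and Thalmaier \cite{CT} obtained explicit upper bounds for the inverse gap and studied them as $T\to0$. As $T\to\infty$, these bounds stay finite if $k_1>0$, grow like $T^2$ if $k_1=0<k_2$, and grow like $\e^{|k_1|T}$ if $k_1<0$. Earlier, Aida \cite{Ai96} had connected the asymptotics of the gap with gradient estimates for harmonic functions. For a different Dirichlet form on infinite paths, that of the stochastic heat equation, Chen, Wu, Zhu and Zhu \cite{CWZZ} proved exponential ergodicity under positive Ricci curvature and non-ergodicity under negative sectional curvature.

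The setting is as follows. Let $B$ be a Brownian motion in $\R^d$ with filtration $(\F_t)$, and let $u$ be the horizontal Brownian motion in the orthonormal frame bundle driven by $B$. Its projection $X$ starts at $x\in M$ and has generator $\frac12\Delta$. For a smooth cylindrical function $F=f(X_{t_1},\dots,X_{t_n})$, where $0<t_1<\dots<t_n\leq T$ and $f\in C^\infty(M^n)$, set
\begin{equation}\label{eq:D}
D_tF=\sum_{i=1}^n\one_{\{t<t_i\}}\,u_{t_i}^{-1}\nabla_if(X_{t_1},\dots,X_{t_n}),\qquad
\En(F,F)=\E\int_0^T|D_tF|^2\,\vd t .
\end{equation}
This form is closable. We denote the domain of its closure by $\Dom_T$. Its generator is the Ornstein-Uhlenbeck operator, whose spectral gap is
$$\gap_T(x)=\inf\big\{\En(F,F)\colon F\in\Dom_T,\ \Var(F)=1\big\}.$$
Clearly $\gap_T(x)$ is non-increasing in $T$.

\begin{theorem}\label{th1}
Let $M$ be a closed connected Riemannian manifold.
\begin{enumerate}[\rm(i)]
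\item If $\tM$ is isometric to $\R^k\times N$ with $0\leq k\leq d$ and $N$ compact, then
$$\inf_{T>0}\,\inf_{x\in M}\gap_T(x)>0.$$
\item Otherwise there is a constant $C$ such that
$$\gap_T(x)\leq C/T\qquad\text{for all }T\geq3,\ x\in M.$$
\end{enumerate}
\end{theorem}

\begin{remark}
If $\Gamma$ is finite, the gap is uniformly positive for \emph{every} metric, however negative its curvature is in places. This is in contrast with loop space, where a simply connected manifold may have no gap even for fixed $T$ \cite{Eb02}. If $M$ is aspherical, the gap is uniformly positive only for flat metrics. The condition in (i) is the conclusion of the Cheeger-Gromoll theorem \cite{CG}, so it holds whenever $\Ric\geq0$. Conversely, for Ricci-flat $M$ the known bound $\gap_T\geq1$ and part (ii) recover the splitting of $\tM$.
\end{remark}

Our second result identifies the exponential rate of decay. Let $P_t$ be the heat semigroup of $\frac12\Delta$ on $\tM$, and define
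\begin{equation}\label{eq:theta}
\vartheta=\sup\Big\{\lambda>0\colon\ P_t|\nabla h|^2(x)=O(\e^{-\lambda t})\text{ for some non-constant harmonic $h$ on $\tM$}\Big\},
\end{equation}
where the estimate is meant for $t\to\infty$ and $\sup\emptyset=0$. By the Harnack inequality, $\vartheta$ does not depend on $x\in\tM$. It is the best exponential rate at which a non-constant martingale $h(X_t)$ on $\tM$ can converge in mean square.

\begin{theorem}\label{th2}
For every closed connected Riemannian manifold $M$ and every $x\in M$,
$$\lim_{T\to\infty}\frac1T\log\gap_T(x)=-\vartheta .$$
\end{theorem}

Let $\lambda_0$ be the bottom of the $L^2$ spectrum of $-\frac12\Delta$ on $\tM$.

\begin{corollary}\label{cor}
The rate $\vartheta$ has the following properties.
\begin{enumerate}[\rm(i)]
\item $0\leq\vartheta\leq\lambda_0$. In particular $\gap_T(x)=\e^{-o(T)}$ if $\Gamma$ is amenable.
\item $\vartheta=\lambda_0$ if $\tM$ carries a non-constant harmonic function with finite Dirichlet integral. Moreover $\vartheta=\lambda_0$ for every closed surface.
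\item $\vartheta>0$ if a subgroup of finite index in $\Gamma$ has a non-elementary word-hyperbolic quotient.
\item If $M$ has constant sectional curvature $-1$, then
$$\vartheta=\begin{cases}(d-1)^2/8,& d\leq5,\\ d-3,& d\geq5.\end{cases}$$
\end{enumerate}
\end{corollary}

\begin{remark}
In case (iv) the estimates of \cite{FW,CT} give the exponent $d-1$, which is therefore not sharp in any dimension. For a non-flat torus our results give $\e^{-o(T)}\leq\gap_T(x)\leq C/T$. We do not determine the exact order in such cases, nor whether $\vartheta>0$ for every non-amenable $\Gamma$. The lower bound in Theorem \ref{th1}\,(i) comes from a compactness argument and is not explicit.
\end{remark}

The idea of testing with harmonic functions, which gives the easy inequality in Theorem \ref{th2}, should be credited to \cite{Ai96}. The main step here is the opposite inequality. We show that, over a long time window, the growth of the damped parallel transport can be replaced by the best constant in a gradient estimate for $P_t$ on $\tM$. The price is a term that involves only variations with fixed endpoints, and this term does not accumulate from one window to the next. The argument uses the irreducibility of the Dirichlet form on pinned path space, which goes back to Aida \cite{Ai98,Ai00} and Eberle \cite{Eb03}. Theorem \ref{th1}\,(ii) has a different source: off the Euclidean factor, stochastic parallel transport loses its direction exponentially fast, and so time averages have small gradients.

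The paper is organized as follows. In Section \ref{Sect:2} we compare the gap with gradient estimates on $\tM$ and prove the results stated above. Section \ref{Sect:3} treats paths of infinite length. There we identify the kernel of the Ornstein-Uhlenbeck operator and show that Theorem \ref{th1}\,(i) does not extend to the log-Sobolev inequality.

\section{Proofs of main results}\label{Sect:2}

From now on $X$ and $u$ denote the lifted processes over $\tM$, started at $x\in\tM$. We write $p_t$ for the heat kernel of $\tM$ and $\ptr_t=u_tu_0^{-1}$ for the parallel transport. The symbol $\|\cdot\|$ denotes the norm in $L^2(\P)$ or in $L^2(\P\otimes\vd t)$. Positive constants $c,C$ may change from line to line. Let $C^1_b$ denote the bounded $C^1$ functions with bounded gradient. Let $\Cyl_T$ be the class of functions $f(X_{t_1},\dots,X_{t_n})$ with $0<t_1<\dots<t_n\leq T$ and $f\in C_b^1(\tM^n)$. On this class $D$ is again defined by \eqref{eq:D}.

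Put $R_t=u_t^{-1}\Ric\,u_t$, and define matrices $Q_{s,t}$ for $s\leq t$ by
$$\frac{\vd}{\vd t}Q_{s,t}=-\frac12Q_{s,t}R_t,\qquad Q_{s,s}=\mathrm{id}.$$
Then $Q_{s,r}=Q_{s,t}Q_{t,r}$ for $s\leq t\leq r$, and the operator norm of $Q_{s,t}$ is at most $\e^{K(t-s)/2}$. The damped gradient is
\begin{equation}\label{eq:damped}
\tilde D_sF=D_sF-\frac12\int_s^\infty Q_{s,r}R_rD_rF\,\vd r,
\end{equation}
where $D_rF=0$ for $r\geq T$. For $F\in\Cyl_T$ one has the gradient formula and the Clark-Ocone formula \cite{Fa,Hs97,CHL,Hs02}:
\begin{equation}\label{eq:CO}
u_0^{-1}\nabla_x\E_x[F]=\E[\tilde D_0F],\qquad
F=\E[F]+\int_0^T\big\langle\E[\tilde D_sF\,|\,\F_s],\vd B_s\big\rangle .
\end{equation}
The second identity extends to $\Dom_T$ by continuity.

We also need some standard facts about $P_t$. For $f\in C_b^1(\tM)$, formula \eqref{eq:CO} gives
\begin{equation}\label{eq:grad}
|\nabla P_tf|\leq\e^{Kt/2}P_t|\nabla f| .
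\end{equation}
Hence, for bounded $f$,
\begin{equation}\label{eq:var}
\Var_xf(X_t)=\int_0^tP_s|\nabla P_{t-s}f|^2(x)\,\vd s\geq c\,|\nabla P_tf|^2(x),
\end{equation}
where the identity holds for $t>0$ and the inequality for $t\geq1$. The Li-Yau estimates \cite{LY} give the Harnack inequality
\begin{equation}\label{eq:harnack}
p_t(x,\cdot)\leq C_r\,p_{t+1}(y,\cdot)\qquad\text{for }t\geq1,\ d(x,y)\leq r,
\end{equation}
and also $\sup_x\int|\nabla_yp_1(x,y)|^2p_1(x,y)^{-1}\,\vd y<\infty$. Since $\Delta P_1f(x)=-\int\langle\nabla p_1(x,\cdot),\nabla f\rangle$, the latter bound yields $|\Delta P_1f|^2\leq CP_1|\nabla f|^2$. If $v_t\in C^1_b(\tM)$ and $v_s=P_{t-s}v_t$ with $t\geq s+1$, then $\Delta v_s=P_{t-1-s}\Delta P_1v_t$, and so
\begin{equation}\label{eq:lap}
P_s|\Delta v_s|^2\leq C\,P_t|\nabla v_t|^2 .
\end{equation}

Let $\kappa(t)$ be the smallest constant such that
$$|\nabla P_tf|^2\leq\kappa(t)\,P_t|\nabla f|^2\quad\text{on $\tM$, for all }f\in C^1_b(\tM).$$
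Then $\kappa(t)\leq\e^{Kt}$ and $\kappa(s+t)\leq\kappa(s)\kappa(t)$. The following comparison is the source of our lower bounds for the gap.

\begin{theorem}\label{th:comp}
Let $\tau\geq1$ and $q>\e^{K}\kappa(\tau)^{1/2}$. There is a constant $C=C(M,\tau,q)$ such that, for all $T>0$ and all $x$,
$$\gap_T(x)^{-1}\leq C\Big(\sum_{0\leq j\leq T/(\tau+2)}q^j\Big)^2 .$$
\end{theorem}

First we check that the Dirichlet form does not distinguish $M$ from $\tM$.

\begin{lemma}\label{lem:lift}
We have $\Cyl_T\subset\Dom_T$, and on $\Cyl_T$ the closed gradient is given by \eqref{eq:D}.
\end{lemma}

\begin{proof}
By cutting off and mollifying we may assume that $f\in C_0^\infty(\tM^n)$. Let $4r$ be the injectivity radius of $M$. Let $\chi$ be a smooth function equal to $1$ on $[0,r]$ and to $0$ on $[2r,\infty)$. Take a partition of $[0,T]$ that contains the $t_i$ and has mesh at most $1/m$ and $O(m)$ points. Let $y_j\in M$ be the position of the path at the $j$-th point. If consecutive $y_j$ are at distance less than $3r$, the broken geodesic through them lifts to $\tM$. Evaluate $f$ on this lift at the times $t_i$ and multiply by $\prod_j\chi(d(y_{j-1},y_j))$.

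This defines a smooth cylindrical function $F_m$ on $M$ with $|F_m|\leq C$ and $|D_tF_m|\leq Cm$. If the path moves by less than $r/2$ during each interval of the partition, then $F_m=F$ and $DF_m=DF$. The complementary event has probability at most $Cm\e^{-cm}$. Hence $F_m\to F$ and $DF_m\to DF$ in $L^2$.
\end{proof}

Thus $\Cyl_T$ is a core. Taking Riemann sums, we see that $\Dom_T$ also contains the integrals $\int_a^bv_s(X_s)\,\vd s$, $b\leq T$, whenever $v$ and $\nabla v$ are bounded and continuous.

Given $L>0$, we split the gradient on $[0,L]$ into its mean and the rest:
$$\bar DF=\frac1L\int_0^LD_tF\,\vd t,\qquad D^0_tF=D_tF-\bar DF,\quad 0\leq t\leq L.$$
Thus $D^0$ is the gradient along variations that fix the path at times $0$ and $L$.

The next proposition is the irreducibility theorem for pinned path space; see \cite{Ai98,Ai00,Eb03}. We need it for arbitrary endpoints and arbitrary $\Gamma$, so we include a proof. It rests on the following estimate of Chen, Li and Wu \cite[Proposition 3.2]{CLW}. There are $r,\sigma_0,C>0$ such that, for the Brownian bridge in $M$ of duration $\sigma<\sigma_0$ between any two points at distance less than $r$, every smooth cylindrical function $G$ satisfies
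\begin{equation}\label{eq:CLW}
\Var(G)\leq C\,\E\int_0^\sigma|D^0_tG|^2\,\vd t+C\e^{-r^2/(4\sigma)}\|G\|_\infty^2 .
\end{equation}
Here $D^0$ is taken on $[0,\sigma]$.

\begin{proposition}\label{prop:irr}
Let $L>0$. Let $F$ be the $L^2$ limit of smooth cylindrical functions $F_m$ on $M$, with arbitrary time points, such that $\E\int_0^L|D^0_tF_m|^2\,\vd t\to0$. Then $F$ agrees almost surely with a function of $(X_t)_{t\geq L}$. If $F$ is moreover $\F_L$-measurable, then it is a function of $X_L\in\tM$.
\end{proposition}

\begin{proof}
The last claim follows from the first by the Markov property. Replacing $F_m$ by $\tanh F_m$, we may assume $|F_m|\leq1$. Condition on the projection of $(X_t)_{t\geq L}$ to $M$ and pass to a subsequence. We obtain a Brownian bridge $\gamma$ in $M$ of duration $L$ and a function $G(\gamma)$. This function is the $L^2$ limit of smooth cylindrical functions $G_m$ with $|G_m|\leq1$ and $\|D^0G_m\|\to0$. The homotopy class of $\gamma$ is determined by the endpoint of its lift. So it suffices to show that $G$ is almost surely constant on each homotopy class.

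Let $n$ be a large power of $2$, and put $\sigma=L/n$ and $s_j=j\sigma$. Write $z_j=\gamma(s_j)$ and
$$g_n=\E[G\,|\,z_1,\dots,z_{n-1}],\qquad g_{n,j}=\E[G\,|\,z_i,\ i\neq j],\quad 0<j<n.$$
Freeze $\gamma$ outside $I=(s_{j-1},s_{j+1})$. The pinned gradient of $G_m$ on $I$ is obtained from $D^0G_m|_I$ by subtracting its mean, so it tends to $0$ in $L^2$. By \eqref{eq:CLW}, the conditional variance of $G$ is therefore at most $C\e^{-r^2/(8\sigma)}$, almost surely on $\{d(z_{j-1},z_{j+1})<r\}$. By the Markov property and Jensen's inequality, the same bound holds for $\E[(g_n-g_{n,j})^2\,|\,z_i,\ i\neq j]$.

Let $\delta=r/8$, and let $U_j$ be the set of points within distance $\delta$ of both $z_{j-1}$ and $z_{j+1}$. By Varadhan's asymptotics, for large $n$ the conditional density of $z_j$ is at least $\e^{-2\delta^2/\sigma}$ on $U_j$. Hence
\begin{equation}\label{eq:onesite}
\int_{U_j}(g_n-g_{n,j})^2\,\vd z_j\leq C\e^{-cn}\qquad\text{for almost every }(z_i)_{i\neq j}.
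\end{equation}

Now let $\gamma'$ be an independent copy of $\gamma$, and consider the configurations
$$Z^j=\big(\gamma(s_1),\dots,\gamma(s_j),\gamma'(s_{j+1}),\dots,\gamma'(s_{n-1})\big),\qquad 0\leq j<n.$$
Let $\Omega_n$ be the event that $\sup_td(\gamma(t),\gamma'(t))<\delta/2$ and that both paths move by less than $\delta/2$ in each interval $[s_{j-1},s_j]$. On $\Omega_n$, consecutive points of each $Z^j$, including the two endpoints, are less than $\delta$ apart.

The heat kernel of $M$ is at most $Cn^{d/2}$ at times not smaller than $\sigma$. So the law of $Z^j$ is bounded by $Cn^d\,\vd z_j\otimes\nu$, where $\nu$ is an absolutely continuous probability measure in the other coordinates. By time reversal the same is true of $Z^{j-1}$. These two configurations differ only in the $j$-th coordinate, on which $g_{n,j}$ does not depend. Therefore \eqref{eq:onesite} gives
$$\big\|\one_{\Omega_n}\big(g_n(Z^j)-g_n(Z^{j-1})\big)\big\|\leq Cn^{d/2}\e^{-cn}.$$
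Sum over $j$ and let $n\to\infty$. Since $g_n\to G$ in $L^2$, we obtain $G(\gamma)=G(\gamma')$ for almost every pair at uniform distance less than $\delta/2$. Thus $G$ is almost surely constant on each ball of radius $\delta/4$ in the pinned path space. The bridge measure has full support, and each homotopy class is connected and separable. The claim follows.
\end{proof}

In the next lemma the obvious bound would have $\e^{KL/2}$ in place of $\rho$.

\begin{lemma}\label{lem:key}
Let $L\geq2$ and $\rho^2>\e^K\kappa(L-1)$, with $\rho>0$. For each $x\in\tM$ there is an integer $m$ such that
\begin{equation}\label{eq:key}
\big|\E[Q_{0,L}\bar DG]\big|\leq m\|D^0G\|+\rho\|\bar DG\|\qquad\text{for all }G\in\Cyl_L .
\end{equation}
\end{lemma}

\begin{proof}
Suppose not. Then there are $G_m\in\Cyl_L$ with $\E[G_m]=0$ and
$$1=\big|\E[Q_{0,L}\bar DG_m]\big|>m\|D^0G_m\|+\rho\|\bar DG_m\| .$$
By \eqref{eq:CO} the sequence is bounded in $\Dom_L$. A weak limit point $G\in\Dom_L$ satisfies $D^0G=0$. So $D_tG=w$ does not depend on $t$, and
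$$|\E[Q_{0,L}w]|=1,\qquad\rho\|w\|\leq1.$$
By Proposition \ref{prop:irr}, $G=\psi(X_L)$ for a measurable function $\psi$ on $\tM$. We reach a contradiction by showing that
\begin{equation}\label{eq:claim}
|\E[Q_{0,L}w]|^2\leq\e^K\kappa(L-1)\|w\|^2 .
\end{equation}

Replacing $G$ by $n\tanh(G/n)$ multiplies $w$ by a factor in $[0,1]$ that tends to $1$. So we may assume that $\psi$ is bounded. By \eqref{eq:damped} we have $\tilde D_tG=Q_{t,L}w$. Comparing the Clark-Ocone formula with It\^o's formula for $P_{L-t}\psi(X_t)$, we get
$$u_t^{-1}\nabla P_{L-t}\psi(X_t)=\E[Q_{t,L}w\,|\,\F_t]\qquad\text{for almost every }t.$$
Fix such a $t$ in $(L-1,L)$, and let $f=P_{L-t}\psi\in C_b^1(\tM)$. Then $P_t|\nabla f|^2(x)\leq\e^{K(L-t)}\|w\|^2$, and
$$\E[Q_{0,L}w]=\E[Q_{0,t}u_t^{-1}\nabla f(X_t)]=u_0^{-1}\nabla P_tf(x).$$
Since $\kappa(t)\leq\kappa(L-1)\e^{K(t-L+1)}$, this proves \eqref{eq:claim}.
\end{proof}

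\begin{proof}[Proof of Theorem \ref{th:comp}]
Let $L=\tau+1$ and $\ell=\tau+2$. Choose $\rho>0$ with $\rho^2>\e^K\kappa(\tau)$ and $\e^{K/2}\rho<q$. Let $S_m$ be the set of $x\in\tM$ for which \eqref{eq:key} holds. For fixed $G$, all terms of \eqref{eq:key} are continuous in $x$, so $S_m$ is closed. The sets $S_m$ are $\Gamma$-invariant and increase to $\tM$. The heat kernel of $M$ at time $1$ is bounded, and therefore
$$\delta_m:=\sup_x\P_x(X_1\notin S_m)\longrightarrow0.$$
Fix $m$ so large that
\begin{equation}\label{eq:m}
\e^{K/2}\big(\rho+\delta_m^{1/2}\e^{KL/2}\big)\leq q.
\end{equation}
The constants below do not depend on $F$, $T$, $x$ or $s$.

Let $F=f(X_{t_1},\dots,X_{t_n})\in\Cyl_T$, and put
$$Y_s=\E[\tilde D_sF-D_sF\,|\,\F_s],\qquad A(s,t)^2=\E\int_s^t|D_rF|^2\,\vd r .$$
Note that $Y_s=0$ for $s\geq T$. By \eqref{eq:CO},
\begin{equation}\label{eq:varY}
\Var(F)\leq2\,\En(F,F)+2\int_0^T\|Y_s\|^2\,\vd s .
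\end{equation}
Splitting the integral in \eqref{eq:damped} at a time $t>s$ gives
\begin{equation}\label{eq:rec}
Y_s=\E[Q_{s,t}Y_t\,|\,\F_s]-\frac12\,\E\Big[\int_s^tQ_{s,r}R_rD_rF\,\vd r\,\Big|\,\F_s\Big].
\end{equation}
In particular,
\begin{equation}\label{eq:crude}
\|Y_s\|\leq CA(s,s+L)+\e^{KL/2}\|Y_{s+L}\| .
\end{equation}

We first improve \eqref{eq:crude} on the event $\{X_s\in S_m\}$. Let $t=s+L$ and $G=\E[F|\F_t]$. By the Markov property, $G$ is a $C_b^1$ function of $X_t$ and of the $X_{t_i}$ with $t_i\leq t$. Given $\F_s$, it is an element of $\Cyl_L$ for the Brownian motion restarted at time $s$. By the gradient formula in \eqref{eq:CO}, its gradient at a time $r\in(s,t)$ is
$$\E[D_rF-D_tF\,|\,\F_t]+\E[\tilde D_tF\,|\,\F_t]=\alpha_r+Y_t,\qquad\text{where }\alpha_r=\E[D_rF\,|\,\F_t].$$
Let $\bar\alpha$ be the mean of $\alpha$ over $(s,t)$. On this window we have $D^0G=\alpha-\bar\alpha$ and $\bar DG=Y_t+\bar\alpha$. Insert $Y_t=\bar DG-\bar\alpha$ in \eqref{eq:rec}, and apply \eqref{eq:key} conditionally on $\F_s$. Since $\|\alpha\|\leq A(s,t)$, we obtain
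\begin{equation}\label{eq:good}
\big\|\one_{\{X_s\in S_m\}}Y_s\big\|\leq CA(s,s+L)+\rho\,\|Y_{s+L}\| .
\end{equation}

Next we remove the restriction to $S_m$. Use \eqref{eq:rec} with $t=s+1$, and distinguish whether or not $X_{s+1}\in S_m$. The conditional Cauchy-Schwarz inequality gives
$$\|Y_s\|\leq CA(s,s+1)+\e^{K/2}\big\|\one_{\{X_{s+1}\in S_m\}}Y_{s+1}\big\|+\e^{K/2}\delta_m^{1/2}\|Y_{s+1}\| .$$
Apply \eqref{eq:good} and \eqref{eq:crude} at time $s+1$. In view of \eqref{eq:m}, we arrive at
$$\|Y_s\|\leq CA(s,s+\ell)+q\,\|Y_{s+\ell}\| .$$
By iteration,
$$\|Y_s\|\leq C\sum_{0\leq j\leq T/\ell}q^jA\big(s+j\ell,s+(j+1)\ell\big).$$
For each $j$ we have $\int_0^\infty A(s+j\ell,s+(j+1)\ell)^2\,\vd s\leq\ell\,\En(F,F)$. Minkowski's inequality and \eqref{eq:varY} complete the proof.
\end{proof}

For the upper bound on the gap we use the de Rham decomposition $\tM=\R^k\times N$, where $N$ has no non-zero parallel vector field. The subbundle $TN$ of $T\tM$ is parallel and $\Gamma$-invariant.

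\begin{lemma}\label{lem:hol}
There are $c,C>0$ such that every bounded measurable section $V$ of $TN$ over $\tM$ satisfies
$$\big|\E_x[\ptr_t^{-1}V(X_t)]\big|^2\leq C\e^{-2ct}P_t|V|^2(x),\qquad t\geq0,\ x\in\tM.$$
\end{lemma}

\begin{proof}
The operators $\vec P_tV(x)=\E_x[\ptr_t^{-1}V(X_t)]$ form the heat semigroup of the connection Laplacian. They preserve sections of $TN$, and their smooth kernel is dominated by $p_t$. For a unit vector $v\in TN$ at $x$, put
$$W_v(y)=\E_x[\ptr_1v\,|\,X_1=y],\qquad\beta(v)=\E_x|W_v(X_1)|^2\leq1 .$$
By dominated convergence, $\beta$ is continuous. It is also $\Gamma$-invariant, so it attains its maximum $\beta_0$. Since $\langle\vec P_1V(x),v\rangle=\E_x\langle V,W_v\rangle(X_1)$, we have $|\vec P_1V|^2\leq\beta_0P_1|V|^2$. By iteration, it suffices to show that $\beta_0<1$.

Suppose that $\beta(v)=1$. Then $\ptr_1v=W_v(X_1)$ almost surely. The smooth fields $V_t=\vec P_{1-t}W_v$, $0<t<1$, therefore satisfy
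$$\ptr_t^{-1}V_t(X_t)=\E[\ptr_1^{-1}W_v(X_1)\,|\,\F_t]=v .$$
This martingale is constant. By It\^o's formula and the positivity of $p_t$, we get $\nabla V_t=0$ on $\tM$. So $V_t$ is a parallel field with $V_t(x)=v$. This is impossible, because all parallel fields are tangent to $\R^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
(i) By Lemma \ref{lem:lift} we may work on $\R^k\times N$. The Wiener measure is a product, and $\En$ is the sum of the forms of the two factors. So the Poincar\'e inequality tensorizes. The Euclidean factor has gap $1$. It remains to treat the closed simply connected manifold $N$, which we may assume is not a point.

On $N$, inequality \eqref{eq:var} and the spectral gap of $\Delta$ give, for $t\geq2$,
$$\|\nabla P_tf\|_\infty^2\leq C\e^{-ct}\int_N|\nabla f|^2 .$$
Also $p_t\geq c$ for $t\geq2$. Hence $\kappa(t)\leq C\e^{-ct}$, and Theorem \ref{th:comp} applies with some $q<1$.

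(ii) Now the de Rham factor $N$ is non-compact. Let $\mathscr B$ be the set of measurable functions $f\colon\tM\to[-1,1]$ that depend only on the $N$-coordinate. This set is stable under $P_t$ and under $\Gamma$. Fix $T\geq1$, and for $r\geq1$ define
$$\nu(r)=\sup\big\{\Var_z\big(P_rf(X_T)\big)\colon f\in\mathscr B,\ z\in\tM\big\}.$$

We claim that there is an $r\geq1$ with
\begin{equation}\label{eq:doubling}
\nu(r+T)>0,\qquad\nu(r)\leq2\nu(r+T).
\end{equation}
Otherwise $\nu(1+jT)\leq2^{-j}$ for all $j$. By \eqref{eq:var}, this implies $|\nabla P_tf|^2\leq C2^{-j}$ for all $f\in\mathscr B$ at $t=1+(j+1)T$. Choose $z,z'$ with the same Euclidean coordinate and $d(z,z')=t^2$. Let $f$ be the indicator of the points whose $N$-coordinate is within $t^2/2$ of that of $z$. Since $\sup_y\E_y\,d(y,X_t)\leq C(1+t)$, we have $P_tf(z)-P_tf(z')\to1$ as $j\to\infty$. But this difference is at most $Ct^22^{-j/2}$. The claim follows.

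Fix such an $r$, and choose $f\in\mathscr B$ and $z$ with $\Var_z(P_{r+T}f(X_T))\geq\nu(r+T)/2$. After a deck transformation we may assume that $d(x,z)\leq\operatorname{diam}M$. For the Brownian motion started at $x$, and for $s$ in $J=[T+1,2T+1]$, put
$$v_s=P_{r+2T+1-s}f,\qquad a(s)^2=\E|\nabla v_s(X_s)|^2,\qquad F=\frac1T\int_Jv_s(X_s)\,\vd s\in\Dom_{2T+1}.$$
Since $v_s(X_s)$ is a martingale, $\E[F|\F_{T+1}]=P_{r+T}f(X_{T+1})$. A variance is the minimum of $\E|\cdot-b|^2$ over constants $b$, so \eqref{eq:harnack} gives
\begin{equation}\label{eq:lowvar}
\Var(F)\geq\Var_x\big(P_{r+T}f(X_{T+1})\big)\geq c\,\nu(r+T).
\end{equation}
On the other hand, by the Markov property at time $T+1$,
$$\int_Ja(s)^2\,\vd s=\E\big[\Var\big(P_rf(X_{2T+1})\,|\,\F_{T+1}\big)\big]\leq\nu(r).$$

Write $\xi_s=u_s^{-1}\nabla v_s(X_s)$, so that $D_tF=T^{-1}\int_{J\cap(t,\infty)}\xi_s\,\vd s$. Each $\nabla v_s$ is a bounded section of $TN$. By Lemma \ref{lem:hol} and the Markov property,
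$$|\E\langle\xi_s,\xi_{s'}\rangle|\leq C\e^{-c|s-s'|}a(s)\,a(s').$$
Hence $\E|D_tF|^2\leq CT^{-2}\int_Ja(s)^2\,\vd s$ for every $t$, and so
$$\En(F,F)\leq C\nu(r)/T.$$
The constants here and in \eqref{eq:lowvar} depend only on $M$. With \eqref{eq:doubling} we conclude that $\gap_{2T+1}(x)\leq C/T$.
\end{proof}

Let $f$ be a bounded locally Lipschitz function on $\tM$ with $P_T|\nabla f|^2(x)<\infty$. Cutting off and mollifying shows that $f(X_T)\in\Dom_T$, with energy $TP_T|\nabla f|^2(x)$. Consequently, if $f(X_t)$ converges almost surely to a non-constant limit, then
\begin{equation}\label{eq:test}
\gap_T(x)\leq C\,T\,P_T|\nabla f|^2(x)\qquad\text{for all large }T.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}]
(a) Let $h$ be a non-constant harmonic function with $P_t|\nabla h|^2(x)=O(\e^{-\lambda t})$, where $\lambda>0$. For large $t_0$, the process $h(X_t)-h(X_{t_0})$, $t\geq t_0$, is a non-zero martingale that is bounded in $L^2$. So $h(X_t)$ converges almost surely to a non-constant limit. Apply \eqref{eq:test} to $f=\tanh h$. Since also $\gap_T\leq\gap_1$ for $T\geq1$, we obtain
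$$\limsup_{T\to\infty}\frac1T\log\gap_T(x)\leq-\vartheta .$$

(b) By submultiplicativity, the limit $\theta=\lim_{t\to\infty}t^{-1}\log\kappa(t)$ exists in $[-\infty,K]$. In Theorem \ref{th:comp}, let $T\to\infty$, then $q\downarrow\e^K\kappa(\tau)^{1/2}$, and then $\tau\to\infty$. This gives
$$\liminf_{T\to\infty}\frac1T\log\gap_T(x)\geq-\max(\theta,0).$$
It remains to prove that $0<\lambda<\theta$ implies $\lambda\leq\vartheta$.

For such $\lambda$, the function $\kappa(t)\e^{-\lambda t}$ is locally bounded and tends to infinity. So there are $t_n\to\infty$ with
$$\kappa(t)\e^{-\lambda t}\leq2\kappa(t_n)\e^{-\lambda t_n}\qquad\text{for }0\leq t\leq t_n .$$
By the definition of $\kappa$ and by $\Gamma$-invariance, we can choose $f_n\in C_b^1(\tM)$ and points $x_n$ in a fixed compact set such that
$$P_{t_n}f_n(x_n)=0,\qquad|\nabla P_{t_n}f_n|(x_n)=1,\qquad\kappa(t_n)P_{t_n}|\nabla f_n|^2(x_n)\leq2 .$$
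Let $v^n_s=P_{t_n-s}f_n$ for $0\leq s\leq t_n$. Then
\begin{equation}\label{eq:decay}
P_s|\nabla v^n_s|^2(x_n)\leq\kappa(t_n-s)\,P_{t_n}|\nabla f_n|^2(x_n)\leq4\e^{-\lambda s}.
\end{equation}
By the identity in \eqref{eq:var}, it follows that $P_s|v^n_s|^2(x_n)\leq4/\lambda$. Thus the $v^n$ are solutions of $\partial_sv+\frac12\Delta v=0$ that are bounded in $L^2_{\rm loc}((0,\infty)\times\tM)$. By interior regularity, along a subsequence $x_n\to x_\infty$ and $v^n\to v$ locally smoothly on $(0,\infty)\times\tM$.

By \eqref{eq:lap} and \eqref{eq:decay},
$$P_s|\Delta v^n_s|^2(x_n)\leq C\e^{-\lambda t}\qquad\text{for }s+1\leq t\leq t_n.$$
Taking $t=t_n$ shows that $\Delta v_s=0$, and hence $\partial_sv=0$. So $v_s=h$ is one harmonic function for all $s$. By Fatou's lemma, $P_s|\nabla h|^2(x_\infty)\leq4\e^{-\lambda s}$.

Finally, \eqref{eq:grad} gives $P_1|\nabla v^n_1|(x_n)\geq\e^{-K/2}$. The second moment bound \eqref{eq:decay} allows us to pass to the limit in this inequality. Hence $h$ is non-constant, and $\lambda\leq\vartheta$.
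\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use the standard facts that $t^{-1}\log p_t(x,x)\to-\lambda_0$ and that $\sup_{x,y}p_t(x,y)\leq C\e^{-\lambda_0t}$ for $t\geq1$. We also use Brooks' theorem \cite{Br81,Br85}: a normal covering of a closed manifold has bottom of the spectrum $0$ if and only if its deck group is amenable.

(i) If $h$ is non-constant, then $|\nabla h|$ is bounded below on some ball. By \eqref{eq:harnack}, $P_t|\nabla h|^2(x)\geq c\,p_{t-1}(x,x)$ for $t\geq2$. Hence $\vartheta\leq\lambda_0$.

(ii) For $t\geq1$ we have $P_t|\nabla h|^2\leq C\e^{-\lambda_0t}\int|\nabla h|^2$, which gives the first claim. If $M$ is a surface of negative Euler characteristic, then $\tM$ is conformal to the unit disc, and we take $h=\operatorname{Re}z$. For all other surfaces $\Gamma$ is amenable, so $\vartheta=\lambda_0=0$.

(iii) Passing to a finite cover does not change $\tM$. So we may assume that $M$ has a normal covering $\widehat M$ whose deck group is non-elementary hyperbolic. Then $\widehat M$ is Gromov hyperbolic, and the bottom of its spectrum is positive. Fix $o\in\widehat M$. For small $\varepsilon>0$, the completion of $\widehat M$ in the metric $\e^{-2\varepsilon d(o,\cdot)}g$ adds exactly the Gromov boundary \cite{BHK}. Let $f$ be the distance to a boundary point in this metric. Then $f$ is bounded, it is non-constant on the boundary, and $|\nabla f|\leq\e^{-\varepsilon d(o,\cdot)}$.

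Brownian motion on $\widehat M$ converges to the boundary, and its exit law has full support \cite{An}. So $f$ has a non-constant limit along Brownian paths. The heat kernel of $\widehat M$ decays exponentially, and balls grow at most exponentially. Splitting at distance $\delta t$ from $o$, with $\delta$ small, therefore gives $P_t|\nabla f|^2(x)\leq C\e^{-ct}$. Lift $f$ to $\tM$, and apply \eqref{eq:test} and Theorem \ref{th2}.

(iv) Let $r_t=d(x,X_t)$. By the heat kernel bounds of Davies and Mandouvalos \cite{DM}, the density of $r_t$ on $[1,\infty)$ is $\exp\big(-(r-\frac{d-1}2t)^2/(2t)\big)$, up to factors polynomial in $r$ and $t$. Moreover $\P(r_t\leq1)=\e^{-(d-1)^2t/8+o(t)}$. Hence both $\E[\e^{-2r_t}]$ and $\E[\e^{-2r_t};r_t\geq1]$ equal $\e^{-at+o(t)}$, where
$$a=\min_{s\geq0}\Big\{2s+\frac12\Big(s-\frac{d-1}2\Big)^2\Big\}.$$
This minimum is the value stated in the corollary.

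In the ball model centred at $x$, a Euclidean coordinate $f$ satisfies $|\nabla f|\leq2\e^{-r}$, and $f(X_t)$ has a non-constant limit. So $\vartheta\geq a$ by \eqref{eq:test} and Theorem \ref{th2}.

Conversely, let $h$ be a non-constant harmonic function. Since $(h-h(x))^2$ is subharmonic, the variance of $h$ on the sphere of radius $r\geq1$ about $x$ is bounded below by a positive constant. By the Poincar\'e inequality on this sphere, the mean of $|\nabla h|^2$ over it is at least $c\,\e^{-2r}$. Thus $P_t|\nabla h|^2(x)\geq\e^{-at+o(t)}$, and $\vartheta\leq a$.
\end{proof}

\section{Extension to paths of infinite length}\label{Sect:3}

In this section we let $T=\infty$ in \eqref{eq:D} and allow smooth cylindrical functions with arbitrary time points. The form is still closable. Indeed, the integration by parts formula of \cite{Dr} applies to Cameron-Martin paths with compact support, and the derivatives of these paths are dense in $L^2([0,\infty);\R^d)$. We denote the domain of the closure by $\Dom_\infty$ and its generator by $\mathcal L_\infty$.

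\begin{theorem}\label{th3}
Let $M$ be a closed connected Riemannian manifold and $x\in M$.
\begin{enumerate}[\rm(i)]
\item The Poincar\'e inequality $\Var(F)\leq C\,\En(F,F)$ holds on $\Dom_\infty$ for some $C$ if and only if $\tM$ is the Riemannian product of a Euclidean space and a compact manifold.
\item A bounded function $F$ belongs to $\ker\mathcal L_\infty$ if and only if $F=\lim_{t\to\infty}h(X_t)$ for a bounded harmonic function $h$ on $\tM$.
\end{enumerate}
In particular, $\ker\mathcal L_\infty$ is the $L^2$ space of the Poisson boundary of $\tM$. It consists of the constants exactly when $\tM$ has the Liouville property.
\end{theorem}

\begin{proof}
Part (i) is Theorem \ref{th1}, because $\bigcup_T\Cyl_T$ is a core. The kernel is closed and stable under truncation, so the last assertion follows from (ii).

Let $h$ be bounded and harmonic. By \eqref{eq:var}, $\nabla h$ is bounded and $\int_0^\infty P_s|\nabla h|^2(x)\,\vd s<\infty$. The functions $F_n=n^{-1}\int_n^{2n}h(X_s)\,\vd s$ converge in $L^2$ to $F=\lim_th(X_t)$. By the Cauchy-Schwarz inequality,
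$$\En(F_n,F_n)\leq2\int_n^{2n}P_s|\nabla h|^2(x)\,\vd s\longrightarrow0 .$$
Hence $F\in\Dom_\infty$ and $\En(F,F)=0$.

Conversely, let $F\in\Dom_\infty$ be bounded with $\En(F,F)=0$. By Proposition \ref{prop:irr}, for every $L$ it is a function of $(X_t)_{t\geq L}$. So $\E[F|\F_s]=v_s(X_s)$, where the $v_s$ are uniformly bounded and $v_s=P_{t-s}v_t$ for $s<t$. By It\^o's formula,
$$\int_0^\infty P_t|\nabla v_t|^2(x)\,\vd t=\Var(F)<\infty.$$
Then \eqref{eq:lap} forces $\Delta v_s=0$, and hence $\partial_sv=0$. Thus $v_s=h$ is a bounded harmonic function, and $F=\lim_th(X_t)$ by martingale convergence.
\end{proof}

The last step is the known coincidence of the tail and invariant $\sigma$-fields; see \cite{Ka}.

The bounds for the gap in \cite{FW,CT} come with log-Sobolev inequalities having the same constants. This is not possible in Theorem \ref{th1}\,(i). We write $\Ent(F^2)=\E[F^2\log F^2]-\E[F^2]\log\E[F^2]$.

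\begin{theorem}\label{th4}
Suppose that $x$ lies on a simple closed geodesic that has a neighbourhood of constant sectional curvature $-1$. If
$$\Ent(F^2)\leq2H\,\En(F,F)\qquad\text{for all }F\in\Dom_T,$$
then $H\geq T/24$. Consequently, every closed simply connected manifold of dimension $d\geq2$ has a metric and a base point for which the Poincar\'e inequality holds on $\Dom_\infty$ and the log-Sobolev inequality fails.
\end{theorem}

\begin{proof}
One can glue a hyperbolic tube into any metric along an embedded contractible circle. So the second statement follows from the first and Theorem \ref{th3}.

Use the half-space model $\{(z,y)\colon z\in\R^{d-1},\ y>0\}$ of hyperbolic space. The distance $r$ to the axis $\{z=0\}$ satisfies $\sinh r=|z|/y$. For small $r_0$, the set $\{r<r_0\}$ covers a tube around the closed geodesic by a local isometry that sends $(0,1)$ to $x$. Our test functions will vanish on paths that leave the tube. We may therefore compute with hyperbolic Brownian motion $X=(z,y)$ started at $(0,1)$.

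The function $b=\log y$ satisfies $|\nabla b|=1$ and $\Delta b=-(d-1)$. Let $\phi(s)=1-s/T$ and $a>0$, and put
$$Z=\exp\Big(a\int_0^T\phi(s)\langle\nabla b(X_s),u_s\,\vd B_s\rangle-\frac{a^2T}6\Big)
=\mathrm{const}\cdot\exp\Big(\frac aT\int_0^Tb(X_s)\,\vd s\Big).$$
The second expression follows from It\^o's formula. Under the probability measure $\Q=Z\,\P$, the process $X$ has the drift $a\phi\nabla b$. Explicitly,
$$\log y_s=W_s+a\Phi(s)-\frac{d-1}2s,\qquad\vd z_s=y_s\,\vd W'_s,\qquad\Phi(s)=\int_0^s\phi,$$
where $W$ and $W'$ are independent $\Q$-Brownian motions. Moreover $\log Z=a\int_0^T\phi\,\vd W+a^2T/6$.

We first estimate the energy. Let $\xi_s=u_s^{-1}\nabla b(X_s)$, so that $D_t\log Z=aT^{-1}\int_t^T\xi_s\,\vd s$. We have
$$\nabla_{\nabla b}\nabla b=0,\qquad\operatorname{tr}\nabla^2(\nabla b)=\nabla\Delta b+\Ric(\nabla b)=-(d-1)\nabla b.$$
Hence $\e^{(d-1)s/2}\xi_s$ is a $\Q$-martingale, and $\E_\Q\langle\xi_s,\xi_{s'}\rangle=\e^{-(d-1)|s-s'|/2}$. It follows that
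\begin{equation}\label{eq:energyZ}
\E_\Q\int_0^T|D_t\log Z|^2\,\vd t\leq4a^2 .
\end{equation}

Next we show that the path stays near the axis when $a$ is large. Let $U_s=\int_0^s\e^{W_t-(d-1)t/2}\,\vd W'_t$; its law does not depend on $a$. Integration by parts gives
$$\e^{W_s-(d-1)s/2}\,\frac{z_s}{y_s}=\e^{-a\Phi(s)}U_s+\int_0^s(U_s-U_t)\,\vd_t\big(\e^{a(\Phi(t)-\Phi(s))}\big).$$
The process $U$ is continuous with $U_0=0$, and $\Phi$ is strictly increasing on $[0,T]$. So, for each fixed path $U$, the right-hand side tends to $0$ uniformly on $[0,T]$ as $a\to\infty$. Thus $\Q(\sup_{s\leq T}r(X_s)>\varepsilon)\to0$ for every $\varepsilon>0$.

Let $\chi_0\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ on $[r_0/2,\infty)$. Put
$$\chi=\chi_0\Big(\sup_{s\leq T}r(X_s)\Big),\qquad F=\chi\sqrt Z .$$
To see that $F\in\Dom_T$, truncate $Z$, replace the supremum and the time integral by discrete versions, and lift as in Lemma \ref{lem:lift}. This gives Lipschitz cylindrical functions on $M$ that converge to $F$ in $L^2$. The gradient of the discretized cutoff is bounded by $\|\chi_0'\|_\infty$. By \eqref{eq:energyZ} and the lower semicontinuity of $\En$, we get $F\in\Dom_T$ and
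$$\En(F,F)\leq2a^2+2T\|\chi_0'\|_\infty^2 .$$
On the other hand, $\E[F^2]\leq1$ and $\E_\Q[\chi^2]\to1$. Therefore, as $a\to\infty$,
$$\Ent(F^2)\geq\E_\Q[\chi^2\log Z]-1=(1+o(1))\,\frac{a^2T}6 .$$
Comparing the last two estimates gives $H\geq T/24$.
\end{proof}

\end{document}
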